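# Global solutions of the cubic wave equation with random data below L² on every compact three-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalized defocusing cubic wave equation on any closed Riemannian three-manifold is almost surely globally well-posed for the standard Gaussian data of every Sobolev regularity s > −1/6. The solutions obey bounds that are polynomial in time. The proof uses no invariant measure. It rests on an a priori estimate that combines metric entropy with Gaussian isoperimetry.

## 1. Introduction

Let $M$ be a smooth compact connected Riemannian three-manifold without boundary. Put
$$D=(1-\Delta)^{1/2},\qquad \mathcal L=\partial_t^2+D^2,\qquad \mathcal H^s=H^s\times H^{s-1},\qquad u[t]=(u(t),\partial_tu(t)).$$
Let $(\varphi_k)$ be a real orthonormal basis with $D\varphi_k=\lambda_k\varphi_k$, and let $\Pi_n=\mathbf 1_{D\le n}$. With independent standard Gaussians $g_k,h_k$, consider the random linear wave
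$$z(t)=\sum_k\lambda_k^{-\alpha}\big(g_k\cos t\lambda_k+h_k\sin t\lambda_k\big)\varphi_k .$$
Almost surely, $z[0]\in\mathcal H^s$ exactly when $s<\alpha-\frac32$. For $\alpha\le\frac32$ the cube of $z$ must be renormalized.

Fix $c\in\mathbb R$. For dyadic $n$ put
$$z^n=\Pi_nz,\qquad c_n=c+|M|^{-1}\sum_{\lambda_k\le n}\lambda_k^{-2\alpha},\qquad P_n(u)=u^3-3c_nu .$$
For $f\in\mathcal H^1$, let $u^n$ be the global finite-energy solution of
$$\mathcal Lu^n+P_n(u^n)=0,\qquad u^n[0]=z^n[0]+f. \tag{1}$$
For an interval $J$, let $S(J)$ be the space of $v\in L^4(J\times M)$ with $v[\cdot]\in C(J;\mathcal H^{1/2})$.

**Theorem.** *Let $\alpha>4/3$. Almost surely, $(z^n)^2-c_n$ and $P_n(z^n)$ converge to distributions $z^{(2)}$ and $z^{(3)}$, and the following statements hold for every $f\in\mathcal H^1$.*

1. *The functions $v^n=u^n-z^n$ converge in $S([-T,T])$ for every $T$. Hence $u^n\to u=z+v$ in $C(\mathbb R;H^s)$ for $s<\min(\alpha-\frac32,\frac12)$.*
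2. *The limit $v$ is the unique solution in these spaces of*
$$\mathcal Lv+v^3+3zv^2+3z^{(2)}v+z^{(3)}=0,\qquad v[0]=f. \tag{2}$$
*It depends continuously on $f$.*
3. *There are $C=C(\alpha)$ and a finite random constant $C_\omega$ such that, for $T\ge1$,*
$$\sup_n\|v^n\|_{L^4([-T,T]\times M)}\le C_\omega T^C(1+\|f\|_{\mathcal H^1}). \tag{3}$$

### Previous results

Burq and Tzvetkov proved almost sure local well-posedness on compact three-manifolds below the deterministic threshold $s=1/2$ [6]. They then proved global well-posedness on $\mathbb T^3$ for $s\ge0$ [7]. De Suzzoni treated $\mathbb S^3$ [17]. Imekraz obtained global solutions on every closed three-manifold for $s>0$, with very general randomizations [11]. In the scale above, these global results correspond to $\alpha>3/2$.

Below $L^2$, Oh, Pocovnicu and Tzvetkov constructed *local* solutions on $\mathbb T^3$ for $\alpha>5/4$ [15]. Oh, Wang and Zine extended this to $\alpha>1$ [16]. Both papers raise the problem of globalization in their §1.1, the second for the stochastically forced equation.

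Global solutions of singular cubic wave equations were known by two methods. One requires an invariant measure, as in the theorem of Bringmann, Deng, Nahmod and Yue on the Gibbs measure on $\mathbb T^3$ [5]. The other is the $I$-method of Gubinelli, Koch, Oh and Tolomeo [9], which handles the logarithmic divergences of dimension two.

To my knowledge, no global result was known for the data above with $\alpha<3/2$ on any three-manifold, including the torus. There $c_n$ diverges like a power of $n$. The theorem covers the whole range $\alpha>4/3$ in which [15] obtains a local theory from the expansion $u=z+v$. I do not treat $1<\alpha\le4/3$.

I make no claim of optimality, but the exponent has a physical meaning. At $\alpha=4/3$ the wave-action spectrum $\lambda^{1-2\alpha}$ is $\lambda^{-5/3}$, the Kolmogorov–Zakharov spectrum of constant energy flux for this equation [14].

### Idea of the proof

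The argument of [7] bounds $\int \partial_tv\,v^2z$ by $\|z\|_\infty$ times the energy of $v$. This is unavailable below $L^2$. We write instead
$$u^n=w+\sum_N(Z_N+\Gamma_N).$$
Here $Z_N$ replaces the part of $z$ at frequency $N$ and nearly solves $\mathcal LZ_N+3w^2Z_N=0$. The small term $\Gamma_N$ removes the remaining interactions.

Putting a potential into the linear evolution is an idea from the local theories of Bringmann [4] and Deng, Nahmod and Yue [8]. There the potential is independent of the high-frequency Gaussians. Here $w$ depends on all the Gaussians, and we control only its energy $\Lambda$. Three observations replace independence.

- At frequency $N$ only a coarse description of $w$ matters. There are about $\exp(\Lambda N^{2/3})$ such descriptions.
- For all descriptions simultaneously, the Gaussian coefficients lie within distance about $(\Lambda N^{2/3})^{1/2}$ of coefficients for which $Z_N$ has typical size. The difference has energy about $\Lambda N^{2/3}N^{2-2\alpha}$. When $\alpha>4/3$ this is a small fraction of $\Lambda$, so it can be put into $w$.
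- At the same cost, $Z_N$ can be made almost zero wherever $w$ concentrates.

## 2. Notation and tools

Fix $0<\delta<10^{-3}$ with $\alpha\ge\frac43+10\delta$. Implicit constants depend only on $M,\alpha,c,\delta$. The letters $N,L,\Lambda$ denote elements of $\{1,2,4,\dots\}$. Put
$$b=N^{1/6-10\delta}\ \ge\ N^{3/2-\alpha}.$$

Except in (4)–(6), (8) and §7, we assume that $N\ge N_*$, a large constant, and that $T$ is an integer with $1\le T\le N^\delta$. Let $X=[0,T]\times M$. We write $\|\cdot\|_p$ for the norm of $L^p(X)$, $\nabla$ for spatial derivatives and $\partial$ for space-time derivatives. Note that $\|G\|_{L^1L^2}\le T^{1/2}\|G\|_2$. Set
$$\mathcal A(y)=\int_X|\partial y|^2+y^4,\qquad [Y]_N=\|Y\|_\infty+N^{-1}\|\nabla Y\|_\infty .$$

Identify a complex vector $\xi=(\xi_k)_{N/2<\lambda_k\le N}$ with $\sum\xi_k\varphi_k$, and put
$$\zeta(\xi)=\operatorname{Re}D^{-\alpha}e^{-itD}\xi .$$
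The dyadic blocks of $z$ are $z_N=\zeta(\xi_N)$, where the $\xi_N=(g_k+ih_k)$ are independent. We view them as standard Gaussian vectors in real Euclidean spaces.

### Spectral estimates

Call $A=D^2+W$ *admissible* if $W\ge0$ and $\|\nabla^kW\|_{L^\infty}\lesssim_kN^{2+k}$ for all $k$. If $\psi$ lies in the range of $\mathbf 1_{A\le4N^2}$, then
$$\|\nabla^k\psi\|_{L^\infty(M)}\lesssim_kN^{3/2+k}\|\psi\|_{L^2(M)}. \tag{4}$$
Indeed, the identity $D^2\psi=A\psi-W\psi$ gives $\|\psi\|_{H^{2m}}\lesssim_m N^{2m}\|\psi\|_{L^2}$ by induction, and the Gagliardo–Nirenberg inequality gives (4). Equivalently, $\sum_e|\nabla^ke(x)|^2\lesssim N^{3+2k}$, summed over an orthonormal basis of that range.

We need a localized form of a standard Hilbert–Schmidt inequality [1]. If $A,A'$ are admissible and $F$ is Lipschitz and vanishes on $[4N^2,\infty)$, then
$$\|F(A')-F(A)\|_{HS}\lesssim \operatorname{Lip}(F)\,N^{3/2}\|W'-W\|_{L^2(M)}. \tag{5}$$
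To prove it, take eigenvectors $Ae=\mu e$ and $A'e'=\mu'e'$. Since $(\mu'-\mu)\langle e,e'\rangle=\langle(W'-W)e,e'\rangle$, we have
$$|\langle(F(A')-F(A))e,e'\rangle|\le\operatorname{Lip}(F)\,|\langle(W'-W)e,e'\rangle| .$$
The left side vanishes unless $\mu\le4N^2$ or $\mu'\le4N^2$. Sum the squares, using Parseval's identity in the unrestricted index and (4) in the other.

Let $\sigma_N(x)=\mathbb E\,z_N(t,x)^2$, and let $\gamma_N$ be its mean over $M$. Thus $\gamma_N=c_N-c_{N/2}$ for $N\ge2$. Hörmander's local Weyl law [10] states that $\sum_{\lambda_k\le\lambda}\varphi_k(x)^2=\lambda^3/(6\pi^2)+O(\lambda^2)$ uniformly in $x$. With summation by parts and (4), it gives
$$[\sigma_N]_N\lesssim b^2,\qquad |c_N|\lesssim b^2,\qquad |\sigma_N-\gamma_N|\lesssim b^2/N. \tag{6}$$

### Gaussian estimates

Let $Y$ be a random function on $X$ that is a polynomial of degree at most three in a Gaussian vector. Suppose that at each point $\|Y\|_{L^2(\Omega)}\lesssim B$ and $\|\partial Y\|_{L^2(\Omega)}\lesssim BN^{O(1)}$. Then
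$$\mathbb P\big(\|Y\|_\infty>BN^\delta\big)\lesssim N^{-\delta/2}. \tag{7}$$
Indeed, hypercontractivity [12] and the inequality $\|Y\|_\infty\lesssim\|Y\|_p^{1-4/p}\|Y\|_{W^{1,p}}^{4/p}$, with $p$ large, give $\mathbb E\|Y\|_\infty\lesssim BN^{\delta/2}$.

Next let $Y_i(x)=\langle e^i_x,\xi\rangle$, $1\le i\le k\le3$, be Gaussian fields on $M$. Let $\kappa$ be the norm of the linear map $\xi\mapsto Y_1\in L^2(M)$. Their Wick product satisfies
$$\Big\|\int_M\theta\,{:}Y_1\cdots Y_k{:}\Big\|_{L^2(\Omega)}\lesssim\Big|\int_M\theta(x)\,e^1_x\otimes\dots\otimes e^k_x\,dx\Big|\le\kappa\,\|\theta\|_{L^2}\prod_{i\ge2}\sup_x|e^i_x|. \tag{8}$$
The first inequality is the Wiener chaos isometry. For the second, apply the adjoint of $\xi\mapsto Y_1$ to each coordinate of $\theta\, e^2\otimes\dots\otimes e^k$. For $Y_1=z_N(t)$ we have $\kappa\lesssim N^{-3/2}b$.

For each nonempty set $\mathcal G$ of coefficient vectors, fix a dense sequence in $\mathcal G$. Let $\pi_{\mathcal G}(\xi)$ be its first term within distance $\operatorname{dist}(\xi,\mathcal G)+1$ of $\xi$. This map is Borel and takes countably many values.

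**Lemma 1.** *Let $R\ge1$. Consider at most $e^{R^2}$ sets $\mathcal G$, each satisfying $\mathbb P(\operatorname{dist}(\xi_N,\mathcal G)\le R)\ge\frac12$. With probability at least $1-e^{-R^2}$, all of them satisfy $|\xi_N-\pi_{\mathcal G}(\xi_N)|\le4R$.*

*Proof.* The distance to $\mathcal G$ is 1-Lipschitz and has a median at most $R$. By Gaussian isoperimetry [2], it exceeds $3R$ with probability at most $e^{-2R^2}$. Take a union bound. ∎

## 3. Coarse descriptions

**Lemma 2.** *(a) For each $\Lambda$ there is a set $\mathcal C(\Lambda)$ of at most $\exp(\Lambda N^{2/3+2\delta})$ pairs $(q,K)$ with the following properties. Each $K\subset X$ is a union of $O(\Lambda N^{2/3})$ sets of diameter $O(1/N)$, and each $q$ satisfies*
$$0\le q\le3N^{5/3},\qquad\|q\|_2\lesssim\Lambda^{1/2},\qquad\|\partial q\|_2\lesssim\Lambda^{1/2}N^{5/6}. \tag{9}$$
*Whenever $\mathcal A(y)\le\Lambda$, some pair satisfies*
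$$\|3y^2-q\|_{L^2(X\setminus K)}\lesssim\Lambda^{1/2}N^{-1/6}\log N. \tag{10}$$

*(b) There is a set $\mathcal Y$ of at most $\exp(N^{7/5})$ functions with $[\bar y]_N\lesssim N^{1/3}$ such that, whenever $\mathcal A(y)\le\Lambda$, some $\bar y\in\mathcal Y$ satisfies*
$$\|y-\bar y\|_2\lesssim\Lambda^{1/2}N^{-1/3}. \tag{11}$$

*Proof.* For small $\ell=2^{-j}$, partition $M$ into cells of volume $\simeq\ell^3$, contained in balls of radius $O(\ell)$ with bounded overlap. A *box of size $\ell$* is the product $Q$ of an interval $[i\ell,(i+1)\ell)$ and a cell. Let $Q^*$ be the product of the same interval with the ball, and let $y_Q$ be the mean of $y$ on $Q$. The Poincaré and Sobolev inequalities in dimension four give
$$\ell^{-1}\|y-y_Q\|_{L^2(Q)}+\|y-y_Q\|_{L^4(Q)}\lesssim\|\partial y\|_{L^2(Q^*)}. \tag{12}$$

(a) Let $\mathcal A(y)\le\Lambda$. Put $H=N^{5/6}$ and $q(y)=3\min(y^2,H^2)$. This function satisfies (9). Let $K(y)$ be the union of the boxes of size $1/N$ with
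$$\int_{Q^*}|\partial y|^2+y^4>\varepsilon_0N^{-2/3},$$
where $\varepsilon_0$ is a small constant. There are $O(\Lambda N^{2/3})$ such boxes.

On any other box $|y_Q|\le H/2$, so $0\le 3y^2-q(y)\le12|y-y_Q|^2$ there. By (12),
$$\|3y^2-q(y)\|^2_{L^2(X\setminus K(y))}\lesssim\sum_{Q\not\subset K(y)}\Big(\int_{Q^*}|\partial y|^2\Big)^2\lesssim\Lambda N^{-2/3}. \tag{13}$$

We now encode $q(y)$. For $h\in\{H,H/2,H/4,\dots\}$ with $h\ge1$, put
$$\rho_h(s)=3\min(s^2,h^2)-3\min(s^2,h^2/4),$$
omitting the second term for the smallest $h$. Then $q(y)=\sum_h\rho_h(y)$, and $\rho_h$ is $6h$-Lipschitz. On each box of size $\ell=h^{-1}N^{-1/6}$, let $q_h$ equal $\rho_h(y_Q)$ rounded down to a multiple of $1/N$. By (12),
$$\|\rho_h(y)-q_h\|_2\lesssim h\ell\Lambda^{1/2}+T^{1/2}/N\lesssim\Lambda^{1/2}N^{-1/6}. \tag{14}$$

For the smallest $h$ there are $O(TN^{2/3})$ boxes in total. For any other $h$, the function $q_h$ is nonzero only where $|y_Q|>h/2$. This happens on $O(\Lambda h^{-4}\ell^{-4})=O(\Lambda N^{2/3})$ boxes.

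Each box and each value has $N^{O(1)}$ possibilities. Hence the code $(K(y),(q_h)_h)$ takes at most $\exp(C(\Lambda+T)N^{2/3}\log^2N)$ values. Choose one representative $y'$ for each value, and put $(q(y'),K(y'))$ in $\mathcal C(\Lambda)$. Then (13) and (14) give (10).

(b) Truncate $y$ at height $N^{1/3}$. The $L^2$ error is at most $N^{-1/3}\|y^2\|_2$. Then average on boxes of size $\simeq N^{-1/3}$, round to multiples of $1/N$, and apply $e^{\Delta/N^2}$. The bound (11) follows from (12) and the inequality $\|(1-e^{\Delta/N^2})\psi\|_{L^2}\le N^{-1}\|\nabla\psi\|_{L^2}$, applied to the truncation of $y$. There are at most $\exp(CTN^{4/3}\log N)$ outcomes. ∎

## 4. The wave adapted to a potential

**Proposition 3.** *For each $\Lambda$ and $(q,K)\in\mathcal C(\Lambda)$ there is a smooth random function $Z$ on $X$, determined by $\xi_N$, which always satisfies*
$$[Z]_N\le2N^{1/6-9\delta}. \tag{15}$$
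*Outside an event of probability $O(e^{-N^{2/3}})$, the following holds for all $\Lambda$, all $y$ with $\mathcal A(y)\le\Lambda$, and all pairs in $\mathcal C(\Lambda)$ satisfying (10):*
$$\|(Z-z_N)[0]\|_{\mathcal H^1}+\|\mathcal LZ+3y^2Z\|_{L^1L^2}\lesssim\Lambda^{1/2}N^{-7\delta}, \tag{16}$$
$$\|(Z-z_N)(0)\|_{L^2(M)}+\|Z-z_N\|_2\lesssim\Lambda^{1/2}N^{-5/6-7\delta}. \tag{17}$$

The function $y$ may depend on the Gaussians in any way.

*Proof.* Fix $\Lambda$ and $(q,K)$.

**Step 1: a linear map $\xi\mapsto Z(\xi)$.** For $0\le j\le TN$ put $t_j=j/N$ and $I_j=[t_j-\frac1N,t_j+\frac1N]\cap[0,T]$. Let $W_0=0$. For $j\ge1$, let $W_j$ be $e^{\Delta/N^2}$ applied to the time average of $q$ over $I_j$. By (9) and heat kernel smoothing, $A_j=D^2+W_j$ is admissible.

For $j\ge1$ we have $\|q-W_j\|_{L^2(I_j\times M)}\lesssim N^{-1}\|\partial q\|_{L^2(I_j\times M)}$. Also $\|q\|_{L^1(I_0;L^2)}\lesssim N^{-1/2}\Lambda^{1/2}$. Since $I_j\cap I_{j+1}$ has length $1/N$, it follows that
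$$\sum_j\|q-W_j\|_{L^1(I_j;L^2)}+\frac1N\sum_j\|W_{j+1}-W_j\|_{L^2(M)}\lesssim T^{1/2}\Lambda^{1/2}N^{-1/6}. \tag{18}$$

Choose a real $\beta\in C_c^\infty((\frac14,2))$ equal to 1 on $[\frac12,1]$, and put $m(\lambda)=\lambda^{-\alpha}\beta(\lambda/N)$. Choose $\chi\in C_c^\infty((-1,1))$ with $\sum_j\chi(\cdot-j)=1$, and put $\chi_j(t)=\chi(Nt-j)$. With $D_j=A_j^{1/2}$, define
$$\psi_0=\xi,\qquad\psi_{j+1}=e^{-iD_j/N}\psi_j,$$
$$Z^j(t)=\operatorname{Re}\,m(D_j)e^{-i(t-t_j)D_j}\psi_j,\qquad Z(\xi)=\sum_j\chi_jZ^j .$$
Each map $\xi\mapsto\psi_j$ is an isometry. Moreover $\mathcal LZ^j+W_jZ^j=0$, and $Z(\xi)=\zeta(\xi)$ near $t=0$.

**Step 2: typical bounds.** Let $\xi'$ be the orthogonal projection of $\xi_N$ onto any fixed real subspace. Put $Z=Z(\xi')$ and $k_0=\lceil2/\delta\rceil$. We claim that, with probability $1-O(N^{-\delta/2})$,
$$\begin{aligned}
\|\partial^kZ\|_\infty&\le N^{1/6-9\delta+k}\qquad(0\le k\le k_0),\\
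\|\mathcal LZ+qZ\|_{L^1L^2}&\le\Lambda^{1/2}N^{-9\delta},\\
\|\Pi_{N/4}Z\|_2&\le\Lambda^{1/2}N^{-1}.
\end{aligned} \tag{19}$$

By (4), each $\partial^kZ(t,x)$ is a linear functional of $\xi'$ of norm $O(bN^k)$. The first line follows from (7).

For the second line, on $[t_j,t_{j+1}]$ we have
$$\mathcal LZ+qZ=\sum_{i=j}^{j+1}\chi_i(q-W_i)Z^i+(2\chi_{j+1}'\partial_t+\chi_{j+1}'')(Z^{j+1}-Z^j).$$
The $i$-th term of the sum has expected $L^2(M)$ norm $O(b\|q(t)-W_i\|_{L^2})$. With $s=t-t_{j+1}$ and $F_s(\mu)=m(\sqrt\mu)e^{-is\sqrt\mu}$, we also have
$$Z^{j+1}-Z^j=\operatorname{Re}\,\big(F_s(A_{j+1})-F_s(A_j)\big)\psi_{j+1}.$$
Since $|s|\le1/N$, both $F_s$ and $N^{-1}\partial_sF_s$ have Lipschitz constant $O(N^{-\alpha-2})$. By (5), the last term therefore has expected $L^2(M)$ norm
$$\lesssim N^2\cdot N^{-\alpha-2}\cdot N^{3/2}\|W_{j+1}-W_j\|_{L^2}\le b\|W_{j+1}-W_j\|_{L^2}.$$
Now (18) gives $\mathbb E\|\mathcal LZ+qZ\|_{L^1L^2}\lesssim T^{1/2}\Lambda^{1/2}N^{-10\delta}$. Apply Markov's inequality.

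For the third line, note that $\Pi_{N/4}m(D_j)=\Pi_{N/4}(m(D_j)-m(D))$. By (5),
$$\mathbb E\|\Pi_{N/4}Z\|_2^2\lesssim N^{-2\alpha-1}\cdot\frac1N\sum_j\|W_j\|_{L^2}^2\lesssim\Lambda N^{-2\alpha-1}.$$
This proves the claim.

**Step 3: vanishing on $K$.** Choose an $N^{-1-\delta}$-net of $K$ with $O(\Lambda N^{2/3+4\delta})$ points. Let $V$ be the real subspace of those $\xi$ for which all derivatives of $Z(\xi)$ of order less than $k_0$ vanish on the net. Its codimension is $O(\Lambda N^{2/3+4\delta})$. Set
$$\mathcal G=\{\xi\in V:\ Z(\xi)\text{ satisfies (19)}\}.$$
For $\xi\in\mathcal G$, Taylor's formula gives
$$|Z(\xi)|\lesssim N^{1/6-\delta k_0}\le N^{-1}\quad\text{on }K. \tag{20}$$

Let $\xi'$ be the projection of $\xi_N$ onto $V$, and put $R^2=\Lambda N^{2/3+6\delta}$. Then $\mathbb E|\xi_N-\xi'|^2=\operatorname{codim}V\lesssim N^{-2\delta}R^2$. Together with Step 2, this shows that $\mathbb P(\operatorname{dist}(\xi_N,\mathcal G)\le R)\ge\frac12$.

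**Step 4: moving the coefficients.** Define $Z=Z(\pi_{\mathcal G}(\xi_N))$. It always satisfies (19) and (20), and hence (15). Apply Lemma 1 to the sets indexed by $\mathcal C(\Lambda)$, and sum over $\Lambda$. Outside an event of probability $O(e^{-N^{2/3}})$, we get $|\xi_N-\pi_{\mathcal G}(\xi_N)|\le4R$ in every case. Therefore
$$\|(Z-z_N)[0]\|_{\mathcal H^1}+N\|(Z-z_N)(0)\|_{L^2}\lesssim N^{1-\alpha}R\le\Lambda^{1/2}N^{-7\delta}.$$

By (10) and (15) off $K$, and by (20) on $K$, we have $\|(3y^2-q)Z\|_{L^1L^2}\lesssim\Lambda^{1/2}N^{-8\delta}$. With (19), this proves (16).

Finally, (9) and (19) give $\|\mathcal L(Z-z_N)\|_{L^1L^2}\lesssim T^{1/2}\Lambda^{1/2}N^{1/6-9\delta}$. The linear energy estimate bounds $\|Z-z_N\|_{L^\infty H^1}$ by the same quantity. Hence
$$\|(1-\Pi_{N/4})(Z-z_N)\|_2\lesssim T\Lambda^{1/2}N^{-5/6-9\delta}.$$
The third line of (19) controls the low frequencies. This proves (17). ∎

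## 5. The remaining interactions

Expanding the cubes gives
$$P_N(y+\Psi+Z)-P_{N/2}(y+\Psi)=3y^2Z+F_N(y,\Psi,Z), \tag{21}$$
where
$$F_N(y,\Psi,Z)=3(2y\Psi+\Psi^2-c_{N/2})Z+3(y+\Psi)(Z^2-\gamma_N)+Z^3-3\gamma_NZ .$$
If $\bar y\in\mathcal Y$ and $|\Psi|,|Z|,|Z'|\le N^{1/6}$, then
$$|F_N(\bar y,\Psi,Z)-F_N(\bar y,\Psi,Z')|\lesssim N^{1/2}|Z-Z'|. \tag{22}$$

Let $\Omega_N$ be the event that $|z_N|\le N^{1/6-9\delta}$ on $[0,\lfloor N^\delta\rfloor]\times M$. By (7), $\mathbb P(\Omega_N^c)\lesssim N^{-\delta/2}$.

**Proposition 4.** *For each $\Lambda$, let $\mathcal B(\Lambda)$ be a deterministic list of at most $\exp(\Lambda N^{3/2})$ functions $\Psi$ with $[\Psi]_N\le N^{1/6}$. For each $\Psi$ in these lists and each $\bar y\in\mathcal Y$, there is a random $\Gamma\in C^1([0,T];C^\infty(M))$, determined by $\xi_N$, which always satisfies*
$$\Gamma[0]=0,\qquad\|\Gamma\|_\infty\le N^{-1/3-8\delta},\qquad\|\nabla\Gamma\|_\infty\le N. \tag{23}$$
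*On $\Omega_N$, outside an event of probability $O(e^{-N})$, we have for all $\Lambda$, $\Psi\in\mathcal B(\Lambda)$ and $\bar y\in\mathcal Y$*
$$\|\mathcal L\Gamma+F_N(\bar y,\Psi,z_N)\|_{L^1L^2}\lesssim\Lambda^{1/2}N^{-8\delta}. \tag{24}$$

*Proof.* Fix $\Psi$ and $\bar y$. Put
$$a_1=3(2\bar y\Psi+\Psi^2-c_{N/2}),\qquad a_2=3(\bar y+\Psi),\qquad a_3=1,$$
so that $[a_k]_N\lesssim N^{2/3-k/6}$. With $\zeta=\zeta(\xi)$, define
$$F^\circ(\xi)=a_1\zeta+a_2(\zeta^2-\sigma_N)+\zeta^3-3\sigma_N\zeta,$$
$$\Gamma(\xi)(t)=-\int_0^t\frac{\sin((t-t')D)}{D}\,\Pi_{N^{5/3}}F^\circ(\xi)(t')\,dt' .$$

First take $\xi=\xi_N$. Then $F^\circ=\sum_ka_k\,{:}\zeta^k{:}$. Differentiating either $a_k$ or a Gaussian factor costs a factor $N$. So, at each time, (8) gives for a function $\theta$ and a vector field $\Theta$
$$\|\langle F^\circ,\theta\rangle\|_{L^2(\Omega)}\lesssim N^{-5/6-10\delta}\|\theta\|_{L^2},\qquad\|\langle\nabla F^\circ,\Theta\rangle\|_{L^2(\Omega)}\lesssim N^{1/6-10\delta}\|\Theta\|_{L^2}.$$
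If $\phi=(1-N^{-2}\Delta)\theta$, then $\langle F^\circ,\phi\rangle=\langle F^\circ,\theta\rangle+N^{-2}\langle\nabla F^\circ,\nabla\theta\rangle$. Consequently
$$\|\langle F^\circ,\phi\rangle\|_{L^2(\Omega)}\lesssim N^{-5/6-10\delta}\|(1-N^{-2}\Delta)^{-1/2}\phi\|_{L^2}.$$

Apply this with $\phi$ the kernel of the operator in the definition of $\Gamma$, or its derivative in $x$. By (4), for $i=0,1$,
$$\|\nabla^i\Gamma(t,x)\|_{L^2(\Omega)}\lesssim TN^{-5/6-10\delta}\Big(\sum_{L\le2N^{5/3}}\frac{L^{1+2i}}{(1+L/N)^2}\Big)^{1/2}.$$
The right side is $O(N^{-1/3-9\delta})$ for $i=0$ and $O(N^{1-9\delta})$ for $i=1$. The $L^2(\Omega)$ norms of $\partial\Gamma$ and $\partial\nabla\Gamma$ are $N^{O(1)}$ because of the frequency cutoff. By (7), the set
$$\mathcal G=\{\xi:\ [\zeta(\xi)]_N\le2N^{1/6-9\delta}\text{ and }\Gamma(\xi)\text{ satisfies (23)}\}$$
has Gaussian measure at least $\frac12$.

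For $\xi\in\mathcal G$ we have $[F^\circ]_N\lesssim N^{2/3-9\delta}$, so $\|(1-\Pi_{N^{5/3}})F^\circ\|_{L^1L^2}\lesssim TN^{-9\delta}$. By (6),
$$F_N(\bar y,\Psi,\zeta)-F^\circ=(a_2+3\zeta)(\sigma_N-\gamma_N)=O(N^{-1/3}).$$
Thus, for $\xi\in\mathcal G$,
$$\|\mathcal L\Gamma(\xi)+F_N(\bar y,\Psi,\zeta(\xi))\|_{L^1L^2}\lesssim N^{-8\delta}. \tag{25}$$

Define $\Gamma=\Gamma(\xi')$ with $\xi'=\pi_{\mathcal G}(\xi_N)$. Apply Lemma 1 with $R^2=2\Lambda N^{3/2}$, and sum over $\Lambda$. Outside an event of probability $O(e^{-N})$,
$$\|\zeta(\xi')-z_N\|_{L^\infty L^2}\lesssim N^{-\alpha}R\lesssim\Lambda^{1/2}N^{-7/12}.$$
By (22), replacing $\zeta(\xi')$ by $z_N$ in (25) costs $O(T\Lambda^{1/2}N^{-1/12})$. This proves (24). ∎

The change of coefficients here is larger than in Proposition 3. It is affordable because it does not affect the initial data.

## 6. The a priori bound

We now prove (3). By time reversal it suffices to work on $[0,T]$ with $T$ an integer. We add the subscript $N$ to $\mathcal C$ and $\mathcal Y$.

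### The almost sure event

Fix $T$. We define random lists $\mathcal B_N(\Lambda)$ recursively. For the least dyadic $N\ge\max(N_*,T^{1/\delta})$, each list is $\{0\}$. Given the lists at scale $N$, let $\mathcal B_{2N}(\Lambda)$ consist of $0$ and all sums $\Psi+Z+\Gamma$ where, for some $\Lambda'\le\Lambda$:

- $\Psi\in\mathcal B_N(\Lambda')$;
- $Z$ is attached by Proposition 3 to a pair in $\mathcal C_N(\Lambda')$;
- $\Gamma$ is attached by Proposition 4 to $\Psi$ and some $\bar y\in\mathcal Y_N$.

The new list has length at most
$$1+(1+\log_2\Lambda)\exp\big(\Lambda N^{3/2}+\Lambda N^{2/3+2\delta}+N^{7/5}\big)\le\exp\big(\Lambda(2N)^{3/2}\big).$$
By (15) and (23), its members satisfy $[\,\cdot\,]_{2N}\le C\sum_{L\le N}L^{1/6-9\delta}\le(2N)^{1/6}$. So the recursion can continue.

Each entry of $\mathcal B_N(\Lambda)$ is a Borel function of $(\xi_L)_{L<N}$ with countably many values. The lists are therefore independent of $\xi_N$, and Proposition 4 applies conditionally on them.

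Sum the exceptional probabilities over integers $T\le N^\delta$, add $\mathbb P(\Omega_N^c)$, and sum over dyadic $N$. The total is finite. By the Borel–Cantelli lemma, there is almost surely an $N_1(\omega)$ such that $\Omega_N$, (16), (17) and (24) hold for all $N\ge N_1$ and all $T\le N^\delta$. This event does not involve $f$ or $n$.

Almost surely we also have $|g_k|+|h_k|\le C_\omega\lambda_k$. Hence $\|z^N[t]\|_{\mathcal H^1}\le C_\omega N^3$ for all $N$ and $t$. Fix such an $\omega$. The rest of this section is deterministic.

Let $N_0$ be the least dyadic number above $\max(N_1,T^{1/\delta},N_{**})$, where $N_{**}\ge N_*$ is a large constant. For $n\le N_0$, the bound (3) follows from conservation of energy for (1), since $|c_n|\lesssim N_0^{1/3}$. Let $n>N_0$ and write $u=u^n$.

### Decomposing the solution

For $N=2N_0,4N_0,\dots,n$ we choose a number $\Lambda_N$ and a function $\Phi_N$. Start with $\Lambda_{N_0}=1$. Given the earlier choices, put
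$$\Psi_N=\sum_{N_0<L<N}\Phi_L,\qquad w_N=u-\Psi_N-\sum_{N\le L\le n}z_L .$$
Let $\Lambda_N$ be the **least** dyadic number $\ge\Lambda_{N/2}$ for which there is a function $y_N$ with
$$\mathcal A(y_N)\le\Lambda_N,\qquad\|w_N-y_N\|_4\le\Lambda_N^{1/4}N^{-1/3}. \tag{26}$$
Such a number exists because $\mathcal A(w_N)<\infty$.

Apply Lemma 2 to $y_N$, obtaining a pair in $\mathcal C_N(\Lambda_N)$ and a function $\bar y_N$. Let $Z_N$ be the wave attached to this pair. Let $\Gamma_N$ be the function attached to $(\Psi_N,\bar y_N)$. Put $\Phi_N=Z_N+\Gamma_N$. By induction $\Psi_N\in\mathcal B_N(\Lambda_N)$, so (24) applies with $\Lambda_N$.

At the end, set
$$\Lambda=\Lambda_n=\max_N\Lambda_N,\qquad w=u-\sum_{N_0<N\le n}\Phi_N .$$

Interpolating (17) with the supremum bounds on $Z_N$ and $z_N$, and using (23), we get
$$\|\Phi_N-z_N\|_4+\|(\Phi_N-z_N)(0)\|_{L^4(M)}\lesssim\Lambda^{1/4}N^{-1/3-7\delta}. \tag{27}$$
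Now $w_N-w=\sum_{N\le L\le n}(\Phi_L-z_L)$. So, if $N_{**}$ is large,
$$\|w_N-w\|_4\le(\Lambda/2)^{1/4}N^{-1/3}. \tag{28}$$
Together with (26), this gives
$$\|w-y_N\|_4\le2\Lambda^{1/4}N^{-1/3},\qquad\|w\|_4\lesssim\Lambda^{1/4}. \tag{29}$$

The minimality of the $\Lambda_N$ gives a bound in the other direction:
$$\Lambda=1\quad\text{or}\quad\mathcal A(w)>\Lambda/2. \tag{30}$$
Indeed, suppose $\Lambda\ge2$ and $\mathcal A(w)\le\Lambda/2$. By (28), the function $w$ then satisfies (26) with the number $\Lambda/2$ at every scale. By induction $\Lambda_N\le\Lambda/2$ for all $N$, which contradicts $\Lambda_n=\Lambda$.

### The energy estimate

Telescoping $P_n(u)$ gives
$$\mathcal Lw+w^3=3c_{N_0}w-\sum_{N_0<N\le n}E_N, \tag{31}$$
where
$$E_N=\mathcal L\Phi_N+P_N(w+\Psi_N+\Phi_N)-P_{N/2}(w+\Psi_N).$$
We claim that
$$\|E_N\|_{L^1L^2}\lesssim\Lambda^{1/2}N^{-7\delta}. \tag{32}$$

Drop the subscript $N$ from $y,\bar y,\Psi,Z,\Gamma$, and write $G(y)$ for the expression (21). Then
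$$\begin{aligned}
E_N={}&\big[\mathcal LZ+3y^2Z\big]+\big[\mathcal L\Gamma+F_N(\bar y,\Psi,z_N)\big]\\
&+\big[P_N(w+\Psi+Z+\Gamma)-P_N(w+\Psi+Z)\big]+\big[G(w)-G(y)\big]\\
&+\big[F_N(y,\Psi,Z)-F_N(\bar y,\Psi,Z)\big]+\big[F_N(\bar y,\Psi,Z)-F_N(\bar y,\Psi,z_N)\big].
\end{aligned}$$
The first two brackets are controlled by (16) and (24). The other four are bounded pointwise, up to constants and in order, by
$$N^{-1/3-8\delta}(w^2+N^{1/3}),\qquad N^{1/6-9\delta}|w-y|\,(|w|+|y|+N^{1/6}),$$
$$N^{1/3-9\delta}|y-\bar y|,\qquad N^{1/2}|Z-z_N| .$$
By (29), (11) and (17), each has $L^2(X)$ norm $O(T^{1/2}\Lambda^{1/2}N^{-8\delta})$. Since $T\le N^\delta$, this proves (32).

Let $\mathcal E(t)=\frac12\|w[t]\|_{\mathcal H^1}^2+\frac14\|w(t)\|_{L^4}^4$. The initial data are
$$w[0]=f+z^{N_0}[0]-\sum_N(\Phi_N-z_N)[0].$$
Put $B=1+\|f\|_{\mathcal H^1}+\|z^{N_0}[0]\|_{\mathcal H^1}$. By (16) and (27), $\mathcal E(0)\lesssim B^4+\Lambda N_0^{-14\delta}$.

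The standard energy inequality is
$$\sup_t\mathcal E(t)^{1/2}\le\mathcal E(0)^{1/2}+\|\mathcal Lw+w^3\|_{L^1L^2}.$$
By (29), $\|c_{N_0}w\|_{L^1L^2}\lesssim TN_0^{1/3}\Lambda^{1/4}$. So (31) and (32) give
$$\mathcal A(w)\le4T\sup_t\mathcal E\lesssim TB^4+T^3N_0^{2/3}\Lambda^{1/2}+TN_0^{-14\delta}\Lambda .$$
Since $T\le N_0^\delta$ and $N_{**}$ is large, Young's inequality yields
$$\mathcal A(w)\le\Lambda/4+C\big(TB^4+T^6N_0^{4/3}\big).$$
Comparing with (30), we conclude that $\Lambda\lesssim TB^4+T^6N_0^{4/3}$.

Finally, $v^n=w-z^{N_0}+\sum_N(\Phi_N-z_N)$. By (27) and (29),
$$\|v^n\|_4\lesssim\Lambda^{1/4}+T^{1/4}B.$$
Since $N_0\le C_\omega T^{1/\delta}$ and $B\le1+\|f\|_{\mathcal H^1}+C_\omega N_0^3$, this proves (3). ∎

## 7. Passage to the limit

What remains is the standard first-order argument, which goes back to Bourgain [3]. We give the details on a manifold. Write $C^s=B^s_{\infty,\infty}(M)$.

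**Lemma 5.** *Almost surely, $\mathbf z^n=(z^n,(z^n)^2-c_n,P_n(z^n))$ converges in*
$$L^2_{\rm loc}\big(\mathbb R;\ C^{-1/6}\times C^{-1/3}\times H^{-1/2}\big).$$

*Proof.* For $k\le3$ and fixed $t$, let $Y={:}(z^N)^k{:}-{:}(z^{N/2})^k{:}$. This is a sum of Wick products, each containing a factor $z_N$. By (6) and (8),
$$\|Y(x)\|_{L^2(\Omega)}\lesssim b^k,\qquad\|\langle Y,\theta\rangle\|_{L^2(\Omega)}\lesssim N^{-3/2}b^k\|\theta\|_{L^2}.$$

Let $s=k/6-\delta$. The kernel of $D^{-s}$ is $O(d(x,x')^{s-3})$. Its part with $d\le1/N$ has $L^1$ norm $O(N^{-s})$, and the rest has $L^2$ norm $O(N^{3/2-s})$. Hence
$$\|D^{-s}Y(x)\|_{L^2(\Omega)}\lesssim b^kN^{-s}\le N^{-9\delta}.$$
By hypercontractivity, the Wick powers converge almost surely in $L^2_{\rm loc}W^{-s,p}$ for every finite $p$. These spaces embed in the required ones when $p$ is large.

Finally, let $r_n=\sum_{N\le n}\sigma_N-c_n$. By (6) and interpolation, $\|\sigma_N-\gamma_N\|_{C^{1/4}}\lesssim b^2N^{-1/2}$. So $r_n$ converges in $C^{1/4}$. Multiplication is continuous from $C^{1/4}\times C^{-1/6}$ to $C^{-1/6}$, and
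$$(z^n)^2-c_n={:}(z^n)^2{:}+r_n,\qquad P_n(z^n)={:}(z^n)^3{:}+3r_nz^n .$$
The lemma follows. ∎

We use the Strichartz estimate on compact manifolds [13] (see also [6]). If $|J|\le1$, $t_0\in J$ and $\mathcal Lv=G_1+G_2$, then
$$\|v\|_{S(J)}\lesssim\|v[t_0]\|_{\mathcal H^{1/2}}+\|G_1\|_{L^{4/3}(J\times M)}+\|G_2\|_{L^1(J;H^{-1/2})}. \tag{33}$$
We also use two product estimates:
$$\begin{aligned}
\|a\,v\,v'\|_{H^{-1/2}}&\lesssim\|a\|_{C^{-1/6}}\big(\|v\|_{H^{1/2}}\|v'\|_{L^4}+\|v\|_{L^4}\|v'\|_{H^{1/2}}\big),\\
\|a\,v\|_{H^{-1/2}}&\lesssim\|a\|_{C^{-1/3}}\|v\|_{H^{1/2}} .
\end{aligned} \tag{34}$$
To prove them, test against $\theta\in H^{1/2}$ and take finite differences in charts. We have $H^{1/2}\subset L^3\cap B^{1/4}_{12/5,\infty}$ and $\frac5{12}+\frac14+\frac13=1$. So Hölder's inequality bounds $vv'\theta$ in $B^{1/4}_{1,\infty}\subset B^{1/6}_{1,1}$. Similarly, $v\theta$ is bounded in $B^{1/2}_{1,\infty}\subset B^{1/3}_{1,1}$. Besov duality gives (34).

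Let $v\in S([0,T])$ solve an equation of the form (2), with coefficient triple $\mathbf z$. Suppose that $R\ge1$ bounds $\|v[0]\|_{\mathcal H^{1/2}}$, $\|v\|_{L^4([0,T]\times M)}$ and the norm $\|\mathbf z\|$ of Lemma 5 on $[0,T]$. By (33) and (34),
$$\|v\|_{S(J)}\lesssim\|v[t_0]\|_{\mathcal H^{1/2}}+R^3+|J|^{1/4}R^2\|v\|_{S(J)}.$$
Iterating over short intervals gives $\|v\|_{S([0,T])}\le R'$, where $R'\ge1$ depends only on $R$ and $T$.

If $(v',\mathbf z')$ is a second such pair, then
$$\begin{aligned}
\|v-v'\|_{S(J)}\lesssim{}&\|(v-v')[t_0]\|_{\mathcal H^{1/2}}+R'^2\|\mathbf z-\mathbf z'\|\\
&+\big(\|v\|^2_{L^4(J\times M)}+\|v'\|^2_{L^4(J\times M)}+|J|^{1/4}RR'\big)\|v-v'\|_{S(J)} .
\end{aligned}$$
Divide $[0,T]$ into $O_{R,T}(1)$ intervals on which the last term can be absorbed. This gives
$$\|v-v'\|_{S([0,T])}\le C(R,T)\big(\|(v-v')[0]\|_{\mathcal H^{1/2}}+\|\mathbf z-\mathbf z'\|\big). \tag{35}$$

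Each $v^n$ solves (2) with coefficients $\mathbf z^n$ and data $f$. By (3) and Lemma 5, one value of $R$ serves for all $n$. So (35) shows that $(v^n)$ is Cauchy in $S([0,T])$, and its limit solves (2) by (34). The same estimate gives uniqueness and continuous dependence on $f$. Negative times are identical.

Since $z^n\to z$ in $C(\mathbb R;H^s)$ almost surely for $s<\alpha-\frac32$, the theorem is proved. ∎
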